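\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator*{\osc}{osc}
\allowdisplaybreaks

\title{Gradient Estimates for Minimal Solutions of\\ Periodic Variational Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a scale-invariant interior Lipschitz estimate for all minimizers of Moser's variational problem $\int F(x,u,\nabla u)$, where $F$ is periodic in both $x$ and $u$. The dimension is arbitrary and self-intersections are allowed. This gives Lipschitz bounds for minimizers of $\int F(x/\varepsilon,u/\varepsilon,\nabla u)$ that are uniform in $\varepsilon$, although the homogenized integrand is in general neither differentiable nor uniformly convex. We also show that every entire minimal solution of linear growth has a convex rotation set with bounded deviations, and that it stays at bounded distance from a plane if one of its blow-downs is linear.
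\end{abstract}

\section{Introduction}
Minimal solutions of variational problems on a torus were introduced by Moser \cite{Moser86} as a higher-dimensional counterpart of Aubry--Mather theory, and those without self-intersections were classified by Bangert \cite{Bangert89}. The theory rests on an a priori gradient bound, whose proof uses that the graph of the solution does not cross its integer translates. Minimizers of a Dirichlet problem need not have this property. The purpose of this paper is to prove the gradient estimate without it.

Let $F=F(x,u,p)$ be defined on $\R^n\times\R\times\R^n$, measurable in $x$, of class $C^2$ in $(u,p)$, and $1$-periodic in each of $x_1,\dots,x_n,u$. Throughout the paper we assume that, for some $\Lambda\geq1$,
\begin{equation}\label{structure}
\begin{gathered}
\Lambda^{-1}|\xi|^2\leq F_{pp}\,\xi\cdot\xi\leq\Lambda|\xi|^2,\\
|F_p|+|F_{pu}|\leq\Lambda(1+|p|),\qquad |F|+|F_{uu}|\leq\Lambda(1+|p|^2).
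\end{gathered}
\end{equation}
The smooth integrands of \cite[(3.1)]{Moser86} belong to this class. The basic example is $F=\frac12|p|^2+W(x,u)$, the continuum Frenkel--Kontorova model. Write $F[u]=F(x,u,\nabla u)$. Given $\kappa\geq0$, we call $u\in W^{1,2}_{loc}(\Omega)$ \textit{$\kappa$-minimal} in $\Omega$ if
\begin{align}\label{minimal}
\int_\Omega\big(F[u+\varphi]-F[u]\big)\geq-\kappa\int_\Omega|\varphi|
\end{align}
for all compactly supported $\varphi\in W^{1,2}(\Omega)$. If \eqref{minimal} is required only for $\varphi\geq0$, we call $u$ \textit{$\kappa$-superminimal}. The \textit{minimal solutions} are the $0$-minimal functions; the parameter $\kappa$ allows for a bounded source term. A minimal solution in $\R^n$ is \textit{without self-intersections} if, for each $(k,j)\in\Z^{n+1}$, the function $u(x+k)-u(x)-j$ is positive, negative or identically zero.

Moser \cite[Theorems 2.1 and 3.1]{Moser86} proved that a minimal solution without self-intersections has bounded gradient and has a rotation vector $\alpha\in\R^n$, for which
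\begin{align}\label{planelike}
|u(x)-u(0)-\alpha\cdot x|\leq C(1+|\alpha|)\quad\text{in }\R^n.
\end{align}
For a general minimizer in $B_R$, the scale-invariant estimate available is the H\"older estimate of Giaquinta and Giusti \cite{GG82}, and the gradient bound derived from it deteriorates as $R\to\infty$. The known results on entire minimizers that may have self-intersections assume a bounded gradient or \eqref{planelike}; see \cite[Section 8]{Bangert89} and \cite{JV09}, and, for $F=\frac12|p|^2+W(u)$, \cite{FV12,WW13}.

Much more is known when $F$ does not depend on $u$. Uniform Lipschitz estimates go back to Avellaneda and Lin \cite{AL87} for linear equations. Moser and Struwe \cite{MS92} classified the solutions of linear growth of nonlinear periodic equations, and Armstrong and Smart \cite{AS16} proved large-scale Lipschitz estimates for uniformly convex integrands; see Koch and Sch\"affner \cite{KS25} for operators of $p$-Laplace type. The Lipschitz bounds in these works come either from De Giorgi's theory for $u(x+k)-u(x)$ or from the $C^{1,\alpha}$ regularity of the homogenized equation. Neither is available when $F$ depends on $u$. The difference $u(x+k)-u(x)$ then obeys a comparison principle only at integer levels. The homogenized integrand, which is the minimal average action, is strictly convex \cite{Senn91}, but in general it has corners at rationally dependent slopes \cite{Senn95} and is not uniformly convex. For the sine-Gordon integrand it differs from a multiple of $|\alpha|$ by an exponentially small term near $\alpha=0$.

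This leaves the question whether the Lipschitz estimate holds for all minimizers of Moser's problem. Our main theorem answers it affirmatively. To our knowledge, it is new even for $F=\frac12|p|^2+W(x,u)$ with $W$ smooth.

\begin{thm}\label{thm1}
Let $u$ be $\kappa$-minimal in $B_R$. Then, with $C=C(n,\Lambda)$,
\begin{align}\label{main}
\frac1\rho\osc_{B_\rho}u\leq C\Big(1+\frac1R\osc_{B_R}u+\kappa R\Big)\quad\text{for all }1\leq\rho\leq R.
\end{align}
\end{thm}

Since $F$ is only measurable in $x$, the restriction $\rho\geq1$ is necessary. A pointwise bound follows if, for some $\beta\in(0,1]$,
\begin{align}\label{holder}
|F_p(x,u,p)-F_p(y,u,p)|\leq\Lambda|x-y|^\beta(1+|p|).
\end{align}
We state it in the form used in homogenization.

\begin{corollary}\label{cor1}
Let $0<\varepsilon\leq\frac12$ and $f\in L^\infty(B_1)$. Let $u_\varepsilon$ be a bounded local minimizer in $B_1$ of
\begin{align*}
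\int\Big(F\big(\tfrac x\varepsilon,\tfrac u\varepsilon,\nabla u\big)-fu\Big)\,dx,
\end{align*}
and put $L=1+\osc_{B_1}u_\varepsilon+\Vert f\Vert_{L^\infty}$. Then
\begin{align*}
|u_\varepsilon(x)-u_\varepsilon(y)|\leq C(n,\Lambda)\,L\,(|x-y|+\varepsilon)\quad\text{for }x,y\in B_{1/2}.
\end{align*}
If \eqref{holder} holds, then $\Vert\nabla u_\varepsilon\Vert_{L^\infty(B_{1/2})}\leq C(n,\Lambda,\beta,L)$.
\end{corollary}

Theorem \ref{thm1} comes from a more precise statement: a bound on the slopes of $u$ at one large scale persists, with a small loss, at all smaller scales above the period. For a convex, positively one-homogeneous function $\psi$ on $\R^n$ and a ball $B$ of radius $\rho$, define
\begin{align*}
E_\psi(u;B)=\frac1\rho\sup_{x,y\in B}\big(u(x)-u(y)-\psi(x-y)\big).
\end{align*}
When $\psi(\xi)=\alpha\cdot\xi$, this is the flatness $\rho^{-1}\osc_B(u-\alpha\cdot x)$.

\begin{thm}\label{thm2}
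There is $C_1=C_1(n,\Lambda)$ such that the following holds for $\delta\in(0,1]$ and $H=\exp(C_1\delta^{-C_1})$. Let $M\geq1$ and $|\psi(\xi)|\leq M|\xi|$, and let $u$ be $\kappa$-minimal in $B_R$ with $\kappa R\leq M$. If $E_\psi(u;B_R)\leq M/H$, then
\begin{align*}
E_\psi(u;B_\rho)\leq\delta M\quad\text{for all }H\leq\rho\leq R.
\end{align*}
\end{thm}

We next turn to entire solutions. A \textit{blow-down} of $u$ is a locally uniform limit of $u(R_jx)/R_j$ with $R_j\to\infty$. The following theorem extends Moser's rotation vector to every minimal solution of linear growth.

\begin{thm}\label{thm3}
Let $u$ be a minimal solution in $\R^n$ with $L=\liminf_{R\to\infty}R^{-1}\osc_{B_R}u<\infty$. Then $\osc_{B_1(x)}u\leq C(n,\Lambda)(1+L)$ for all $x$, and $\nabla u$ is bounded if \eqref{holder} holds. Moreover, there is a unique nonempty compact convex set $\mathcal K\subset\R^n$ such that, for every $k\in\Z^n$,
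\begin{align}\label{rotation}
\max_{\alpha\in\mathcal K}\alpha\cdot k\leq\sup_{x\in\R^n}\big(u(x+k)-u(x)\big)\leq\max_{\alpha\in\mathcal K}\alpha\cdot k+3n+4.
\end{align}
For every blow-down $U$ of $u$, the closed convex hull of the essential range of $\nabla U$ is $\mathcal K$.
\end{thm}

\begin{corollary}\label{cor2}
Let $u$ be a minimal solution in $\R^n$, and suppose that for some $\alpha\in\R^n$
\begin{align*}
\liminf_{R\to\infty}\frac1R\sup_{B_R}|u-\alpha\cdot x|=0.
\end{align*}
Then \eqref{planelike} holds with $C=C(n,\Lambda)$. In particular, minimal solutions of sublinear growth are bounded.
\end{corollary}

\begin{remark}
For Moser's smooth integrands, Bangert \cite[Theorem (8.4)]{Bangert89} proved that a minimal solution satisfying \eqref{planelike} has no self-intersections if $(-\alpha,1)$ is rationally independent. By Corollary \ref{cor2}, it is enough that one blow-down be $\alpha\cdot x$. We do not address Bangert's question for rationally dependent slopes, and we do not claim that $\mathcal K$ is always a point.
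\end{remark}

The proof does not use the homogenized problem. We compare $u$ with a lower envelope $v$ of its integer translates. Wherever $u-v$ passes an integer, we exchange pieces of the two graphs and round off the corner. This is the classical mechanism behind non-crossing and strict convexity results \cite{Moser86,Senn91}. An explicit rounding at all integer levels at once turns it into a Caccioppoli inequality with a logarithmic weight, similar to the weight in Moser's Harnack inequality \cite{Moser61}. That inequality gives a decay estimate for the union of the balls on which the slope is too large, in the manner of Caffarelli and Peral \cite{CP98}. Finally, in place of an excess decay we iterate a Lipschitz bound whose leading coefficient is exactly one, a device used by He \cite[Section 3]{He26} for $k$-Hessian equations. The loss at each step is only a negative power of a logarithm. It is summable because the scales are chosen doubly exponentially.

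Section 2 collects the local estimates that we need. Section 3 proves the Caccioppoli inequality. Theorems \ref{thm1} and \ref{thm2} and Corollary \ref{cor1} are proved in Section 4, and Section 5 treats entire solutions. Unless stated otherwise, $c$ and $C$ denote positive constants depending only on $n$ and $\Lambda$. For a ball $B$, we write $aB$ for the concentric ball with $a$ times the radius.

\section{Local Estimates}
The class \eqref{structure} is invariant under translations in $x$, so all statements about balls centered at the origin apply to any center. By \eqref{structure},
\begin{align}\label{growth}
c|p|^2-C\leq F(x,u,p)\leq C(1+|p|^2).
\end{align}
The first lemma is the regularity theorem of De Giorgi, in the form due to Giaquinta and Giusti. We always use the continuous representative of a $\kappa$-minimal function.

\begin{lemma}\label{lem21}
There is $\gamma=\gamma(n,\Lambda)\in(0,1)$ with the following property. Let $B$ be a ball of radius $\rho$, let $M\geq1$, and assume $\kappa\rho\leq M$.

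\textup{(i)} If $u$ is $\kappa$-minimal in $B$, then $u$ is continuous and
\begin{align*}
\osc_{\sigma B}u\leq C\sigma^\gamma\Big(\osc_Bu+M\rho\Big)\quad\text{for }0<\sigma\leq1.
\end{align*}

\textup{(ii)} If $v$ is bounded and $\kappa$-superminimal in $B$, then
\begin{align*}
\int_{\frac12B}|\nabla v|^2\leq C\rho^{n-2}\Big(\osc_Bv+M\rho\Big)^2.
\end{align*}
\end{lemma}
\begin{proof}
Let $x_0$ be the center of $B$. The function $u(x_0+\rho y)/(M\rho)$ is $1$-minimal in $B_1$ for the integrand $M^{-2}F(x_0+\rho y,M\rho u,Mp)$, which still satisfies \eqref{growth}. So we may assume $\rho=M=\kappa=1$, provided we use only \eqref{growth}. Take $\varphi=\mp\chi(u-t)_\pm$ in \eqref{minimal}, where $\chi$ is a cutoff function, and note that $|\varphi|\leq1+(u-t)_\pm^2$. The hole-filling argument gives
\begin{align*}
\int_{B_s}|\nabla(u-t)_\pm|^2\leq\frac{C}{(s'-s)^2}\int_{B_{s'}}(u-t)_\pm^2+C\big|B_{s'}\cap\{(u-t)_\pm>0\}\big|
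\end{align*}
for all $t\in\R$ and all concentric balls $B_s\Subset B_{s'}\Subset B_1$. Thus $u$ belongs to a De Giorgi class, and (i) follows; see \cite{GG82} and \cite[Chapter 7]{Giusti03}. The inequality with the lower sign uses only $\varphi\geq0$, so it holds for $v$. Taking $t=\sup v$ gives (ii).
\end{proof}

\begin{lemma}\label{lem22}
The minimum of finitely many $\kappa$-superminimal functions is $\kappa$-superminimal.
\end{lemma}
\begin{proof}
Let $v=\min(v_1,\dots,v_N)$, and let $\varphi\geq0$ have compact support. Put $I(w)=\int(F[w]+\kappa w)$, the integral being taken over a relatively compact neighborhood of that support. Set $w_0=v+\varphi$ and $w_i=\min(w_{i-1},v_i)$. Since $0\leq(w_{i-1}-v_i)_+\leq\varphi$, we have $I(\max(w_{i-1},v_i))\geq I(v_i)$. Also
\begin{align*}
I(w_i)+I(\max(w_{i-1},v_i))=I(w_{i-1})+I(v_i).
\end{align*}
Hence $I(w_i)\leq I(w_{i-1})$. As $w_N=v$, we obtain $I(v)\leq I(v+\varphi)$.
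\end{proof}

\section{Integral Estimates for Crossing Solutions}
This section bounds how often a minimal function can cross the vertical integer translates of a superminimal one.

\subsection{The Exchange Lemma}
For $z\in\R$ and $0\leq\eta\leq\frac12$, define $s=s(z,\eta)\in[0,1]$ by
\begin{align*}
\cos\pi s=(1-\eta^2)\cos\pi z,
\end{align*}
and set
\begin{align*}
\zeta(z,\eta)=\frac{z+s(z,\eta)}2\quad\text{for }z\geq-\tfrac12,\qquad\zeta(z,\eta)=0\quad\text{for }z\leq-\tfrac12.
\end{align*}
The two formulas agree at $z=-\frac12$. The function $\zeta(\cdot,0)$ is a staircase: it vanishes for $z\leq0$, has slope one on $[2j,2j+1]$, and is constant on $[2j+1,2j+2]$, for $j=0,1,\dots$. The parameter $\eta$ rounds its corners.

For $\eta>0$ and $z>-\frac12$, write $\lambda=1-\eta^2$ and $\omega=\sin\pi s$. Then $\omega^2=\lambda^2\sin^2\pi z+1-\lambda^2$ and $\eta^2\leq1-\lambda^2\leq2\eta^2$. Therefore
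\begin{align}\label{omega}
\max(\eta,|\sin\pi z|)\leq\omega,\qquad\omega^2\leq2(\sin^2\pi z+\eta^2).
\end{align}
Differentiation gives
\begin{align}\label{derivatives}
\theta:=\zeta_z=\frac{\omega+\lambda\sin\pi z}{2\omega}\in[0,1],\qquad\theta(1-\theta)=\frac{1-\lambda^2}{4\omega^2}\geq\frac{\eta^2}{4\omega^2},\qquad|\zeta_\eta|\leq\frac\eta\omega\leq1.
\end{align}
In particular, $\zeta$ is Lipschitz on $\R\times[0,\frac12]$ and $0\leq\zeta\leq(z+\frac12)_+$.

\begin{lemma}\label{lem31}
Let $u,v\in W^{1,2}_{loc}$, and let $\eta$ be a Lipschitz function with values in $[0,\frac12]$. Put $z=u-v$, $Z=\zeta(z,\eta)$ and
\begin{align}\label{defect}
D=F[u-Z]+F[v+Z]-F[u]-F[v].
\end{align}
Then $D=0$ a.e.\ on $\{\eta=0\}\cup\{z\leq-\frac12\}$. Almost everywhere else,
\begin{align*}
D\leq-c\,\frac{\eta^2|\nabla z|^2}{\sin^2\pi z+\eta^2}+C\eta^2\big(1+|\nabla u|^2+|\nabla v|^2\big)+C|\nabla\eta|^2.
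\end{align*}
\end{lemma}
\begin{proof}
Let $a=Z$, $b=z-Z$, $P=\nabla a$ and $Q=\nabla b$. Then $v+Z=v+a$, $u-Z=v+b$ and $u=v+a+b$. At a fixed point $x$, let $\bar a,\bar b\in[-\frac12,\frac12]$ be congruent to $a,b$ modulo one, and set
\begin{align*}
G(\sigma,\tau)=F\big(x,\,v+\sigma\bar a+\tau\bar b,\,\nabla v+\sigma P+\tau Q\big).
\end{align*}
By periodicity in $u$, we have $D=G(1,0)+G(0,1)-G(1,1)-G(0,0)$. Thus
\begin{align}\label{mixed}
D=-\int_0^1\!\!\int_0^1\Big(F_{pp}P\cdot Q+F_{pu}\cdot(\bar aQ+\bar bP)+F_{uu}\,\bar a\bar b\Big)\,d\sigma\,d\tau.
\end{align}
On $\{\eta=0\}\cup\{z\leq-\frac12\}$, one of $a,b$ is an integer. Almost everywhere on $\{a\in\Z\}$ we have $\bar a=0$ and $P=0$, and likewise for $b$. This proves the first assertion.

On the remaining set, the chain rule and \eqref{derivatives} give
\begin{align*}
P=\theta\nabla z+Y,\qquad Q=(1-\theta)\nabla z-Y,\qquad|Y|\leq\frac\eta\omega|\nabla\eta|\leq|\nabla\eta|.
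\end{align*}
With $X=\eta|\nabla z|/\omega$, it follows that
\begin{align}\label{principal}
F_{pp}P\cdot Q\geq\frac{X^2}{4\Lambda}-\Lambda X|\nabla\eta|-\Lambda|\nabla\eta|^2.
\end{align}
To bound the other two terms in \eqref{mixed}, we use $a+b=z$ and $a-b=s$, which yield
\begin{gather*}
2\sin\pi a\sin\pi b=-\eta^2\cos\pi z,\\
2\sin\pi a\cos\pi b=\sin\pi z+\omega,\qquad2\cos\pi a\sin\pi b=\sin\pi z-\omega.
\end{gather*}
Recall that $2|\bar a|\leq|\sin\pi a|$ and $2|\bar b|\leq|\sin\pi b|$. The first identity gives $|\bar a\bar b|\leq\eta^2$. By the first two identities and \eqref{omega}, $4\sin^2\pi a\leq\eta^4+4\omega^2\leq5\omega^2$. Hence $|\bar a|\leq\omega$, and in the same way $|\bar b|\leq\omega$. Finally,
\begin{align*}
2\omega(1-\theta)=-2\cos\pi a\sin\pi b+\eta^2\sin\pi z,\qquad2\omega\theta=2\sin\pi a\cos\pi b-\eta^2\sin\pi z.
\end{align*}
Multiplying these by $\sin\pi a$ and $\sin\pi b$ respectively, and using the first identity again, we get $|\bar a|(1-\theta)\leq\eta^2/\omega$ and $|\bar b|\theta\leq\eta^2/\omega$. Consequently,
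\begin{align}\label{lower}
|\bar aQ+\bar bP|\leq2\eta(X+|\nabla\eta|),\qquad|\bar a\bar b|\leq\eta^2.
\end{align}
Let $\Gamma=1+|\nabla u|+|\nabla v|+|\nabla\eta|$. In \eqref{mixed} we have $|F_{pu}|\leq C\Gamma$ and $|F_{uu}|\leq C\Gamma^2$. By \eqref{principal}, \eqref{lower} and Young's inequality,
\begin{align*}
D\leq-\frac{X^2}{8\Lambda}+C\eta^2\Gamma^2+C|\nabla\eta|^2.
\end{align*}
The upper bound for $\omega^2$ in \eqref{omega} completes the proof.
\end{proof}

\subsection{A Caccioppoli Inequality}
For $0<\mu\leq\frac12$, define the nondecreasing Lipschitz function
\begin{align*}
g_\mu(t)=\int_1^{\max(t,1)}\frac{d\tau}{\sqrt{\sin^2\pi\tau+\mu^2}}.
\end{align*}

\begin{proposition}\label{pro31}
Let $M,A\geq1$, $\kappa r\leq M$ and $Mr\geq8A$. Let $u,v\in W^{1,2}(B_{2r})$, with $u$ $\kappa$-minimal and $v$ $\kappa$-superminimal, and suppose that $w:=u-v\leq A$. Put $e=M^2+|\nabla u|^2+|\nabla v|^2$. Then for every Lipschitz function $0\leq\chi\leq1$ vanishing outside $B_r$,
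\begin{align}\label{caccioppoli}
\int_{\{\chi=1\}}|\nabla g_\mu(w)|^2\leq C\int_{B_r}\big(\chi^2e+|\nabla\chi|^2\big)+\frac{CA}{\mu^2Mr}\int_{B_{2r}\cap\{w>0\}}e.
\end{align}
\end{proposition}
\begin{proof}
Write $\mathcal I=\int_{B_{2r}\cap\{w>0\}}e$. Let $m=\lceil A\rceil$ and $N=\lfloor Mr/2\rfloor$, so that $m\leq2A\leq Mr/4\leq N$. Divide $B_{3r/2}\setminus B_r$ into $N$ concentric shells of equal width; this width is at least $1/M$. Let $\Sigma$ be the union of the $m$ shells that contribute least to $\mathcal I$. Then
\begin{align}\label{shells}
\int_{\Sigma\cap\{w>0\}}e\leq\frac mN\,\mathcal I\leq\frac{8A}{Mr}\,\mathcal I.
\end{align}
Let $S$ be the radial Lipschitz function that vanishes in $B_r$, increases linearly by one across each shell of $\Sigma$, and is constant on the other shells and outside $B_{3r/2}$. Then $|\nabla S|\leq M$, the function $S$ is integer valued off $\Sigma$, and $S=m\geq A$ outside $B_{3r/2}$.

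Set $Z=\zeta(w-1-S,\mu\chi)$. Then $0\leq Z\leq A$, and $Z$ vanishes outside $B_{3r/2}\cap\{w>0\}$. Define $D$ by \eqref{defect} with this $Z$. We apply \eqref{minimal} to $u$ with $\varphi=-Z$ and to $v$ with $\varphi=Z$. Since $\kappa\leq M/r$ and $M^2\leq e$, adding the two inequalities gives
\begin{align}\label{Dlower}
\int_{B_{2r}}D\geq-2\kappa\int_{B_{2r}}Z\geq-\frac{2A}{Mr}\,\mathcal I.
\end{align}

Off $\Sigma$, replacing $v$ by $v+1+S$ does not change $D$, by periodicity. So Lemma \ref{lem31} applies there with $z=w-1-S$ and $\eta=\mu\chi$. It shows that $D=0$ a.e.\ outside $B_r\cup\Sigma$. In $B_r$ we have $z=w-1$, and therefore
\begin{align*}
\int_{B_r}D\leq-c\mu^2\int_{\{\chi=1\}}|\nabla g_\mu(w)|^2+C\mu^2\int_{B_r}\big(\chi^2e+|\nabla\chi|^2\big).
\end{align*}
On $\Sigma$ we have $\chi=0$, so $|\nabla Z|\leq|\nabla w|+M$. Hence $|D|\leq Ce$ a.e.\ on $\Sigma$, and $D=0$ a.e.\ where $w\leq0$. Combining these bounds with \eqref{shells} and \eqref{Dlower} gives \eqref{caccioppoli}.
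\end{proof}

The first term on the right of \eqref{caccioppoli} does not depend on $\mu$. The next lemma shows that the left side grows like $|\log\mu|^2$ wherever $w$ varies by a definite amount.

\begin{lemma}\label{lem32}
Let $B$ and $B'$ be balls and $k\in\R^n\setminus\{0\}$, with $B'\cup(B'+k)\subset B$. Let $w\in W^{1,2}(B)$ and $L\geq1$. If $w(x+k)\geq\max(w(x),1)+L$ for $x\in B'$, then
\begin{align*}
\int_B|\nabla g_\mu(w)|^2\geq c\,\frac{L^2}{|k|^2}\,|\log\mu|^2\,|B'|.
\end{align*}
\end{lemma}
\begin{proof}
For $t\geq1$, periodicity of the integrand gives
\begin{align*}
g_\mu(t+1)-g_\mu(t)\geq\int_0^1\frac{d\tau}{\pi\tau+\mu}\geq\frac{|\log\mu|}\pi.
\end{align*}
Thus $G=g_\mu(w)$ satisfies $G(x+k)-G(x)\geq L|\log\mu|/(2\pi)$ on $B'$. Since $B$ is convex, $\int_{B'}|G(x+k)-G(x)|^2\,dx\leq|k|^2\int_B|\nabla G|^2$.
\end{proof}

\section{Interior Gradient Estimates}
We now show that a Lipschitz bound with an additive error can be improved to one with a much smaller error, at the cost of a small increase in the slope.

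\subsection{Improvement of the Additive Error}
Fix $c_0=\min\big(\gamma,\frac1{2n},4^{-n-3}\big)$.

\begin{proposition}\label{pro41}
There is $C_0=C_0(n,\Lambda)\geq1$ with the following property. Let $\delta\in(0,1]$, $M\geq1$ and $\kappa r\leq M$. Let $\psi$ be convex and positively one-homogeneous, with $|\psi(\xi)|\leq2M|\xi|$. Suppose that $u$ is $\kappa$-minimal in $B_r$ and
\begin{align}\label{hypothesis}
u(x)-u(y)\leq\psi(x-y)+Mh\quad\text{for }x,y\in B_r,
\end{align}
where the ratio $\Theta=r/h$ satisfies $\exp(C_0\delta^{-C_0})\leq\Theta\leq h$. Then, with $\ell=h\Theta^{-c_0}$,
\begin{align}\label{conclusion}
u(x)-u(y)\leq\psi(x-y)+\delta M|x-y|+M\ell\quad\text{for }x,y\in B_{c_0r}.
\end{align}
\end{proposition}
\begin{proof}
Put $t_0=10^{-n-1}\delta$ and $\sigma=c_1t_0^{1/\gamma}$, where $c_1=c_1(n,\Lambda)\leq\frac12$ is fixed in Step 3. Since $\Theta\leq h$, we have $\ell\geq h^{1-c_0}\geq\Theta^{1/2}$. For $C_0$ large, it follows that
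\begin{align}\label{large}
\sigma\ell\geq\sqrt n,\qquad t_0\ell\geq2\sqrt n,\qquad h/t_0\leq c_0r/100.
\end{align}
For $x\in B_{r/2}$, \eqref{hypothesis} gives $\osc_{B_h(x)}u\leq5Mh$. By Lemma \ref{lem21}(i) and $c_0\leq\gamma$,
\begin{align}\label{unit}
\osc_{B_{\sqrt n}(x)}u\leq CMh^{1-\gamma}\leq CM\ell\quad\text{for }x\in B_{r/2}.
\end{align}

\medskip\noindent\textbf{Step 1. Bad balls.}
Let $t_0\leq t\leq1$. Call a ball $B\subset B_r$ \textit{$t$-bad} if its radius is at least $\ell$ and $E_\psi(u;B)>tM$. By \eqref{hypothesis}, the radius of such a ball is less than $h/t$. For $s\leq r/16$, let $\Omega(t,s)$ be the union of the $t$-bad balls with center in $B_s$.

We claim that there is a finite family of $t$-bad balls $B_i=B_{\rho_i}(x_i)$ with $x_i\in B_s$, such that the balls $4B_i$ are disjoint and
\begin{align}\label{cover}
\Omega(t,s)\subset\bigcup_i20B_i,\qquad40B_i\subset B_{r/8},\qquad\osc_{40B_i}u\leq200M\rho_i.
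\end{align}
Indeed, for each center $x\in B_s$ of a $t$-bad ball, choose a bad radius $\rho(x)$ larger than half the supremum of the bad radii at $x$. Apply Vitali's covering lemma to the balls $B_{4\rho(x)}(x)$. The selected family is finite because $\rho(x)\geq\ell$, and it satisfies the first inclusion. The second follows from \eqref{large}. The ball $40B_i$ is not $t$-bad, so $E_\psi(u;40B_i)\leq M$, and this gives the oscillation bound. We call $\{B_i\}$ a \textit{covering family} of $\Omega(t,s)$. Note that
\begin{align}\label{volume}
\sum_i|B_i|\leq|\Omega(t,s)|\leq20^n\sum_i|B_i|.
\end{align}

\medskip\noindent\textbf{Step 2. The lower envelope.}
Fix $t\in[t_0,\frac1{10}]$ and $s\in[c_0r,r/64]$. For $k\in\Z^n$ let
\begin{align*}
J(k)=\big\lceil\psi(k)+tM(|k|+\ell)\big\rceil.
\end{align*}
In $B_{r/2}$, define
\begin{align*}
v(x)=\min_{k\in\Z^n,\ |k|\leq r/4}\big(u(x-k)+J(k)\big),\qquad w=u-v.
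\end{align*}
By periodicity, each function $u(\cdot-k)+J(k)$ is $\kappa$-minimal. Hence $v$ is continuous and, by Lemma \ref{lem22}, $\kappa$-superminimal. The choice $k=0$ and \eqref{hypothesis} give, respectively, the two inequalities
\begin{align}\label{wbounds}
-2tM\ell\leq w\leq Mh.
\end{align}
If $k$ realizes the minimum at $x$, then
\begin{align*}
tM(|k|+\ell)\leq J(k)-\psi(k)=u(x)-u(x-k)-\psi(k)-w(x)\leq Mh+2tM\ell.
\end{align*}
So $|k|\leq2h/t\leq r/8$. If $j\in\Z^n$, $|j|\leq r/8$ and $x+j\in B_{r/2}$, we may therefore use $k+j$ in the minimum at $x+j$. Since $\psi$ is subadditive,
\begin{align}\label{vlip}
v(x+j)-v(x)\leq J(k+j)-J(k)\leq\psi(j)+tM|j|+1.
\end{align}
By \eqref{unit}, we also have $\osc_{B_{\sqrt n}(x)}v\leq CM\ell$ for $x\in B_{r/4}$. Together with \eqref{vlip}, this yields $\osc_{B_\rho(x)}v\leq CM\rho$ whenever $B_\rho(x)\subset B_{r/8}$ and $\ell\leq\rho\leq r/16$.

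Let $e=M^2+|\nabla u|^2+|\nabla v|^2$. By the last bound, \eqref{cover} and Lemma \ref{lem21}(ii), every ball $B_i$ of every covering family satisfies
\begin{align}\label{energy}
\int_{20B_i}e\leq CM^2|B_i|.
\end{align}
If $x\in B_{4s}$ and $w(x)>0$, then $u(x)-u(x-k)-\psi(k)>tM(|k|+\ell)$ for a minimizing $k$, so the ball $B_{|k|+\ell}(x)$ is $t$-bad. Thus $B_{4s}\cap\{w>0\}\subset\Omega(t,4s)$. Applying \eqref{volume} and \eqref{energy} to a covering family of $\Omega(t,4s)$, we obtain
\begin{align}\label{cost}
\int_{B_{4s}\cap\{w>0\}}e\leq CM^2|\Omega(t,4s)|.
\end{align}

\medskip\noindent\textbf{Step 3. Crossings inside a bad ball.}
Let $\{B_i\}$ now be a covering family of $\Omega(10t,s)$. Fix $i$ and write $\rho=\rho_i$. There are $y,y'\in B_i$ with
\begin{align*}
u(y)-u(y')>\psi(y-y')+10tM\rho.
\end{align*}
We apply Lemma \ref{lem21}(i) in $B_\rho(y)$ and $B_\rho(y')$. By \eqref{cover}, we can fix $c_1$ so small that
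\begin{align*}
\osc_{B_{2\sigma\rho}(y)}u+\osc_{B_{2\sigma\rho}(y')}u\leq t_0M\rho.
\end{align*}
Choose $k\in\Z^n$ with $|k-(y-y')|\leq\sqrt n$, and let $B'=B_{\sigma\rho}(y')$. By \eqref{large}, we have
\begin{align*}
|k|\leq3\rho,\qquad B'+k\subset B_{2\sigma\rho}(y),\qquad\psi(y-y')\geq\psi(k)-tM\rho,\qquad tM\rho\geq1.
\end{align*}
For $x\in B'$, these facts and \eqref{vlip} give
\begin{align*}
u(x+k)-u(x)\geq\psi(k)+8tM\rho,\qquad v(x+k)-v(x)\leq\psi(k)+4tM\rho.
\end{align*}
In particular $k\neq0$. By \eqref{wbounds}, $\max(w(x),1)\leq w(x)+3tM\rho$. Hence
\begin{align*}
w(x+k)\geq\max(w(x),1)+tM\rho\quad\text{for }x\in B'.
\end{align*}
Both $B'$ and $B'+k$ lie in $2B_i$. Lemma \ref{lem32} therefore yields, for every $\mu\in(0,\frac12]$,
\begin{align}\label{gain}
\int_{2B_i}|\nabla g_\mu(w)|^2\geq c\,\sigma^nt_0^2\,|\log\mu|^2M^2|B_i|.
\end{align}

\medskip\noindent\textbf{Step 4. Decay of the bad set.}
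Let $\chi=\sum_i\chi_i$, where $0\leq\chi_i\leq1$, $\chi_i=1$ on $2B_i$, $\chi_i=0$ outside $3B_i$, and $|\nabla\chi_i|\leq1$. By \eqref{large}, $\chi$ vanishes outside $B_{2s}$ and $2s\geq8h$. So Proposition \ref{pro31} applies with radius $2s$ and $A=Mh$. Using \eqref{energy}, \eqref{cost}, \eqref{gain} and $h/s\leq C/\Theta$, we get
\begin{align*}
c\,\sigma^nt_0^2\,|\log\mu|^2\sum_i|B_i|\leq C\sum_i|B_i|+\frac{C}{\mu^2\Theta}\,|\Omega(t,4s)|.
\end{align*}
Choose $\mu$ by $|\log\mu|=C'\sigma^{-n/2}t_0^{-1}$, with $C'=C'(n,\Lambda)$ large. Then the first term on the right is absorbed, and $\mu^{-1}\leq\exp(C\delta^{-C})$. By \eqref{volume},
\begin{align}\label{decay}
|\Omega(10t,s)|\leq\frac{C}{\mu^2\Theta}\,|\Omega(t,4s)|.
\end{align}

We apply \eqref{decay} with $t=10^jt_0$ and $s=4^{-j}r/64$ for $j=0,\dots,n$. Since $|B_r|=\Theta^n|B_h|$,
\begin{align*}
|\Omega(\delta,4^{-n-3}r)|\leq(C\mu^{-2})^{n+1}\Theta^{-1}|B_h|<\Theta^{-1/2}|B_h|\leq|B_\ell|,
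\end{align*}
provided that $C_0$ is large enough. Every bad ball has volume at least $|B_\ell|$, so no $\delta$-bad ball has its center in $B_{c_0r}$. For $x,y\in B_{c_0r}$, the ball $B_{|x-y|+\ell}(x)\subset B_r$ is therefore not $\delta$-bad. This gives \eqref{conclusion}.
\end{proof}

\subsection{Completion of the Proofs}
\begin{proof}[Proof of Theorem \ref{thm2}]
Let $T=\exp(C_2\delta^{-C_0})$, with $C_2=C_2(n,\Lambda)$ large, and choose $C_1$ so that $H\geq T^2$. We may assume $R\geq H$. Set $r_0=R$, $\Theta_0=T$ and $h_0=R/T\geq T$. As long as $h_i\geq T$, define
\begin{gather*}
\delta_i=\Big(\frac{C_0}{\log\Theta_i}\Big)^{1/C_0},\qquad h_{i+1}=h_i\Theta_i^{-c_0},\\
\Theta_{i+1}=\min\big(\Theta_i^{1+c_0/2},\,h_{i+1}\big),\qquad r_{i+1}=\Theta_{i+1}h_{i+1}.
\end{gather*}
By induction, $T\leq\Theta_i\leq h_i$ for these indices. In particular $h_{i+1}\leq T^{-c_0}h_i$, so there is a first index $I$ with $h_I<T$. For $i<I$ and $C_2$ large,
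\begin{align*}
r_{i+1}\leq\Theta_i^{-c_0/2}r_i\leq c_0r_i.
\end{align*}

We first sum the losses $\delta_i$. Before the first index at which $\Theta_i=h_i$, the numbers $\log\Theta_i$ form a geometric sequence of ratio $1+c_0/2$. From that index on, $\Theta_{i+1}=h_{i+1}=\Theta_i^{1-c_0}$, so they form a geometric sequence of ratio $1-c_0$. All terms with $i<I$ are at least $\log T$. Hence, for $C_2$ large,
\begin{align}\label{sum}
\sum_{i<I}\delta_i\leq C(\log T)^{-1/C_0}\leq\frac\delta4.
\end{align}

Let $\psi_i(\xi)=\psi(\xi)+M|\xi|\sum_{j<i}\delta_j$. By \eqref{sum}, $|\psi_i(\xi)|\leq2M|\xi|$. The assumption on $E_\psi(u;B_R)$ gives
\begin{align}\label{induction}
u(x)-u(y)\leq\psi_i(x-y)+Mh_i
\end{align}
in $B_{r_0}$ for $i=0$. Suppose that \eqref{induction} holds in $B_{r_i}$ for some $i<I$. Proposition \ref{pro41}, applied with $\delta_i$, then gives it for $i+1$ in $B_{c_0r_i}\supset B_{r_{i+1}}$. Thus \eqref{induction} holds in $B_{c_0r_{i-1}}$ for $1\leq i\leq I$.

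Now let $H\leq\rho\leq R$. Since $h_I<T\leq\delta\rho/2$, there is a smallest index $i\leq I$ with $h_i\leq\delta\rho/2$. If $i\geq1$, then
\begin{align*}
c_0r_{i-1}\geq c_0Th_{i-1}>c_0T\delta\rho/2\geq\rho.
\end{align*}
If $i=0$, then $\rho\leq r_0$. In both cases \eqref{induction} holds in $B_\rho$, and \eqref{sum} yields
\begin{align*}
\rho\,E_\psi(u;B_\rho)\leq\frac\delta4M\cdot2\rho+Mh_i\leq\delta M\rho.
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
We may assume that $\osc_{B_R}u$ is finite. Apply Theorem \ref{thm2} with $\delta=1$, $\psi=0$ and
\begin{align*}
M=H\Big(1+\frac1R\osc_{B_R}u+\kappa R\Big).
\end{align*}
It gives $\osc_{B_\rho}u\leq M\rho$ for $H\leq\rho\leq R$. For $1\leq\rho\leq\min(H,R)$, we have $\osc_{B_\rho}u\leq\osc_{B_{\min(H,R)}}u\leq MH$. Since $H$ depends only on $n$ and $\Lambda$, this proves \eqref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
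The function $u(y)=u_\varepsilon(\varepsilon y)/\varepsilon$ is $\kappa$-minimal in $B_{1/\varepsilon}$ with $\kappa=\varepsilon\Vert f\Vert_{L^\infty}$. For $x\in B_{1/2}$, apply Theorem \ref{thm1} in the ball of radius $1/(2\varepsilon)$ about $x/\varepsilon$. We obtain $\osc_{B_\rho(x)}u_\varepsilon\leq CL\rho$ for $\varepsilon\leq\rho\leq\frac12$, which implies the first assertion.

After subtracting an integer, we therefore have $|u|\leq CL$ in $B_1(x/\varepsilon)$. There $u$ is a weak solution of
\begin{align*}
\operatorname{div}F_p(y,u,\nabla u)=F_u(y,u,\nabla u)-\varepsilon f(\varepsilon y).
\end{align*}
Since $F_u$ vanishes somewhere in each period, $|F_u|\leq\Lambda(1+|p|^2)$. We now use the classical interior estimate \cite{GG84,Lieberman88} for bounded weak solutions of $\operatorname{div}a(y,u,\nabla u)=b(y,u,\nabla u)$ in a unit ball. It applies when $a_p$ is bounded and uniformly elliptic, $a/(1+|p|)$ is bounded and $\beta$-H\"older in $(y,u)$, and $|b|\leq C(1+|p|^2)$. It bounds the gradient in the half ball in terms of these constants and $\sup|u|$. Under \eqref{holder} the conditions are met, with constants depending only on $n,\Lambda,\beta$ and $L$. Since $\nabla u(y)=\nabla u_\varepsilon(\varepsilon y)$, the second assertion follows.
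\end{proof}

\section{Entire Solutions of Linear Growth}
In this section $\kappa=0$. Theorem \ref{thm2} gives the upper bound in \eqref{rotation} up to an error $o(|k|)$. A second application of Proposition \ref{pro31} reduces this error to a constant.

\begin{proof}[Proof of Theorem \ref{thm3}]
\textbf{Step 1. Blow-downs.}
Fix $x_0$, and apply Theorem \ref{thm1} in $B_{R-|x_0|}(x_0)\subset B_R$ along a sequence $R\to\infty$ that realizes $L$. We obtain
\begin{align}\label{global}
\osc_{B_\rho(x_0)}u\leq C(1+L)\rho\quad\text{for all }x_0\in\R^n,\ \rho\geq1.
\end{align}
Under \eqref{holder}, the gradient bound follows as in the proof of Corollary \ref{cor1}. By \eqref{global}, blow-downs exist and are Lipschitz.

Let $U=\lim u(R_j\,\cdot)/R_j$ be a blow-down. Let $\mathcal K$ be the closed convex hull of the essential range of $\nabla U$, and set
\begin{align*}
\psi(\xi)=\max_{\alpha\in\mathcal K}\alpha\cdot\xi,\qquad M=1+\max_{\alpha\in\mathcal K}|\alpha|.
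\end{align*}
Then $U(x)-U(y)\leq\psi(x-y)$ for all $x,y$. Hence $E_\psi(u;B_{R_j}(x_0))\to0$ for each fixed $x_0$. By Theorem \ref{thm2}, for every $\delta\in(0,1]$,
\begin{align}\label{uniform}
E_\psi(u;B_\rho(x_0))\leq\delta M\quad\text{for all }x_0\in\R^n,\ \rho\geq H(\delta).
\end{align}

\medskip\noindent\textbf{Step 2. The upper bound.}
Fix $k\in\Z^n\setminus\{0\}$, and let $q=\lfloor\psi(k)\rfloor+1$. Choose $\delta$ with $2\delta M|k|\leq q-\psi(k)$, and an integer $N$ with $2N|k|\geq H(\delta)$. Applying \eqref{uniform} with $\rho=2N|k|$ gives $u(x+Nk)-u(x)\leq Nq$ for all $x$. Thus the function
\begin{align*}
w(x)=u(x+k)-u(x)-q
\end{align*}
satisfies $\sum_{l=0}^{N-1}w(x+lk)\leq0$. In particular,
\begin{align}\label{return}
\min_{0\leq l<N}w(x+lk)\leq0\quad\text{for every }x\in\R^n.
\end{align}

We claim that $w\leq3n+3$. In the rest of this step, $c'$ and $C'$ may depend on $u,k,N$, but not on the radius $R$. By \eqref{global} and Lemma \ref{lem21}(i), $w$ is bounded and uniformly continuous. Fix $\sigma\in(0,1)$ such that $\osc_{B_\sigma(x)}w\leq\frac12$ for all $x$, and put $d=N|k|+1$. By Lemma \ref{lem21}(ii), the function $e=1+|\nabla u(\cdot+k)|^2+|\nabla u|^2$ satisfies
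\begin{align}\label{localenergy}
\int_{B_{4d}(x)}e\leq C'\quad\text{for all }x.
\end{align}
For an integer $m\geq0$, let $\mathcal N_m(R)$ be the largest cardinality of a subset of $B_R\cap\{w>m\}$ whose points are at mutual distance at least $4d$.

Let $\{x_i\}$ be such a set realizing $\mathcal N_{m+3}(R)$. For each $i$, \eqref{return} provides $0<l<N$ with $w(x_i+lk)\leq0$. For $x\in B_\sigma(x_i+lk)$, we then have $w(x)-m\leq\frac12$ and $w(x-lk)-m\geq\frac52$. Lemma \ref{lem32}, with the vector $-lk$, gives
\begin{align*}
\int_{B_d(x_i)}|\nabla g_\mu(w-m)|^2\geq c'|\log\mu|^2.
\end{align*}
Let $R$ be large. We apply Proposition \ref{pro31} to the minimal solutions $u(\cdot+k)$ and $u+q+m$, with $M=1$, $A=1+\sup|w|$ and $r=2R$. We take $\chi$ equal to one on the balls $B_d(x_i)$ and zero outside the disjoint balls $B_{2d}(x_i)$, with $|\nabla\chi|\leq1$. The set $B_{4R}\cap\{w>m\}$ is covered by $\mathcal N_m(4R)$ balls of radius $4d$. By \eqref{localenergy},
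\begin{align*}
c'|\log\mu|^2\,\mathcal N_{m+3}(R)\leq C'\mathcal N_{m+3}(R)+\frac{C'}{\mu^2R}\,\mathcal N_m(4R).
\end{align*}
Fixing $\mu$ small, we get $\mathcal N_{m+3}(R)\leq C'R^{-1}\mathcal N_m(4R)$. Using this $n+1$ times,
\begin{align*}
\mathcal N_{3n+3}(R)\leq C'R^{-n-1}\mathcal N_0(4^{n+1}R)\leq C'R^{-1}.
\end{align*}
The left side is an integer, so it vanishes for all large $R$. This proves the claim. Since $q\leq\psi(k)+1$, the upper bound in \eqref{rotation} follows.

\medskip\noindent\textbf{Step 3. The lower bound and uniqueness.}
Let $\Phi(k)=\sup_x(u(x+k)-u(x))$. For $\tau>0$ and $N_j=\lfloor\tau R_j\rfloor$,
\begin{align*}
u(R_jy+N_jk)-u(R_jy)\leq N_j\Phi(k).
\end{align*}
Dividing by $R_j$ and letting $j\to\infty$, we find $U(y+\tau k)-U(y)\leq\tau\Phi(k)$. Hence $\nabla U\cdot k\leq\Phi(k)$ almost everywhere, that is, $\psi(k)\leq\Phi(k)$. This completes the proof of \eqref{rotation}.

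Finally, \eqref{rotation} forces $\psi(k)=\lim_{N\to\infty}\Phi(Nk)/N$ for $k\in\Z^n$. A support function is determined by its values on $\Z^n$. So $\mathcal K$ is unique and does not depend on the blow-down.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Here $L\leq2|\alpha|$ and $\alpha\cdot x$ is a blow-down, so $\mathcal K=\{\alpha\}$. Applying \eqref{rotation} to $k$ and $-k$ gives
\begin{align*}
|u(y+k)-u(y)-\alpha\cdot k|\leq3n+4\quad\text{for }y\in\R^n,\ k\in\Z^n.
\end{align*}
Write $x=y+k$ with $|y|<\sqrt n$. By \eqref{global}, $|u(y)-u(0)-\alpha\cdot y|\leq C(1+|\alpha|)$, and \eqref{planelike} follows.
\end{proof}

\end{document}
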